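\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\g}{\mathfrak g}
\newcommand{\Env}{\mathcal U}
\newcommand{\tr}{^{\mathsf T}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tor}{Tor}

\title[Frobenius split Koszul Gorenstein algebras]{Frobenius split Koszul Gorenstein algebras are gamma-positive in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Frobenius split Koszul Gorenstein algebra over a perfect field of characteristic two has a $\gamma$-positive $h$-polynomial. As a consequence, the Ehrhart $h^*$-polynomial of a Gorenstein lattice polytope is $\gamma$-positive whenever its Ehrhart ring over $\mathbb F_2$ is Koszul. This proves the conjectured $\gamma$-positivity of Gorenstein polytopes with a regular unimodular flag triangulation, in a stronger form that requires no triangulation. The theorem also applies to all arithmetically Gorenstein Schubert varieties.
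\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Let $S$ be a commutative standard graded algebra of Krull dimension $d$ over a field $k$. Its \emph{$h$-polynomial} is defined by
\[
\sum_{a\geq0}(\dim S_a)\,t^a=\frac{h_S(t)}{(1-t)^d}.
\]
Put $s=\deg h_S$. If $S$ is Gorenstein, then $h_S$ is palindromic, so there are unique integers $\gamma_i$ with
\[
h_S(t)=\sum_{i=0}^{\lfloor s/2\rfloor}\gamma_i\,t^i(1+t)^{s-2i}.
\]
The polynomial is \emph{$\gamma$-positive} if all the $\gamma_i$ are nonnegative. When $S$ is the Ehrhart ring of a lattice polytope, $h_S$ is the $h^*$-polynomial of the polytope.

Which Gorenstein polytopes have $\gamma$-positive $h^*$-polynomials? Unimodality holds under the integer decomposition property \cite{APPS,APP}, but $\gamma$-positivity has been established only for special families, such as order polytopes of graded posets \cite{Bra}. Ohsugi and Tsuchiya \cite{OT} conjectured it for symmetric edge polytopes, and Ferroni \cite{Fer1} recently found counterexamples. In particular, a regular unimodular triangulation is not enough. The main general conjecture, recorded by Ferroni and Higashitani \cite[Conjecture~3.28]{FH}, is that a regular unimodular \emph{flag} triangulation is enough. It is modelled on the conjectures of Charney and Davis \cite{CD} and Gal \cite{Gal} about flag spheres. See \cite{Fer2} for a recent discussion, where it is reported to hold for Cayley sums of rectangular prisms.

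The rings in these flag conjectures are all \emph{Koszul}, meaning that the residue field has a linear free resolution. Reiner and Welker \cite{RW} initiated the study of the Charney--Davis inequality $\gamma_{s/2}\geq0$ for Koszul Gorenstein algebras, and \cite[Problem~10.3]{PS} asks whether it always holds. D'Al\`i and Venturello \cite{DV} showed that it does not. Their examples are not reduced, and we show that a standard condition on singularities restores this inequality together with all the others.

In characteristic two, $S$ is \emph{Frobenius split} if there is an additive map $\varphi\colon S\to S$ with
\[
\varphi(1)=1\qquad\text{and}\qquad\varphi(f^2g)=f\varphi(g)\quad\text{for all }f,g\in S.
\]
Over a perfect field this is the same as being $F$-pure.

\begin{theorem}\label{thm:main}
Let $S$ be a standard graded algebra over a perfect field of characteristic two. If $S$ is Koszul, Gorenstein and Frobenius split, then $h_S(t)$ is $\gamma$-positive.
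\end{theorem}

Every Ehrhart ring over $\mathbb F_2$ is Frobenius split, so for polytopes the last hypothesis is automatic.

\begin{theorem}\label{thm:polytopes}
If $\mathcal P$ is a Gorenstein lattice polytope whose Ehrhart ring over $\mathbb F_2$ is Koszul, then $h^*_{\mathcal P}(t)$ is $\gamma$-positive. In particular, this holds for every Gorenstein polytope with a regular unimodular flag triangulation.
\end{theorem}

Neither Koszulness nor the splitting can be dropped from Theorem~\ref{thm:main}. The Ehrhart rings of the polytopes in \cite{Fer1} are Gorenstein and Frobenius split, while the algebras in \cite{DV} are Gorenstein and Koszul. The conclusion cannot be replaced by real-rootedness or log-concavity, by \cite[Section~6]{Fer2}. Section~\ref{sec:consequences} gives applications to symmetric edge polytopes, to algebras with a squarefree quadratic initial ideal, and to Schubert varieties.

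The proof realizes $\gamma_i$ as a normalized dimension. Put $m=s+1-2i$. For $e\geq1$, the coefficient of $t^e$ in $(1-t)(1+t)^{2e-1}$ is zero. Therefore
\begin{equation}\label{eq:gamma}
\gamma_i=[t^i]\,\frac{(1-t)\,h_S(t)}{(1+t)^m}
=[t^i]\,\frac{(1-t)^{d+1}}{(1+t)^m}\sum_{a\geq0}(\dim S_a)\,t^a.
\end{equation}
This is the expected dimension, in degree $i$, of the quotient of $S$ by $d+1$ linear forms and $m$ further linear forms of square zero. A reduced ring has no nonzero forms of the second kind, so we use forms whose coefficients are matrices over a division algebra. They define a complex whose Euler characteristic is a positive multiple of $\gamma_i$. Koszul duality and the Gorenstein property show that its derived tensor square is exact in a long range. The splitting then shows that the complex itself is exact in half of that range, which is what \eqref{eq:gamma} requires.

\subsection*{Where the ideas come from}
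Davis and Okun \cite{DO} proved the Charney--Davis inequality for flag $3$-spheres by a vanishing theorem for $\ell^2$-homology. Dimension over a division algebra plays the role of their von Neumann dimension. The use of Frobenius in characteristic two to prove inequalities for $h$-vectors is due to Papadakis and Petrotou \cite{PaPe}. Its extensions to Ehrhart rings and other Gorenstein rings \cite{APPS,APP,AKOPP}, which yield Lefschetz properties and unimodality, are the closest precedents of Theorem~\ref{thm:main}.

Enveloping algebras were embedded in division rings by Cohn \cite{Cohn} and Lichtman \cite{Lic}. The induction in Proposition~\ref{prop:flat} is in the spirit of Hughes \cite{Hug}, and diagonal actions on tensor products with division rings were used by Jaikin-Zapirain and Linton \cite{JL}. The Lie structure in Proposition~\ref{prop:module} is a form of the classical structure theory of Ext algebras (see \cite{Sjo}), and Proposition~\ref{prop:square} is modelled on the construction of Steenrod squares.

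\section{The proof}

Throughout this section $k$ has characteristic two, so no signs appear. Unadorned tensor products are over $k$. The graded dual of a graded space $X$ is denoted by $X^\vee$, so that $(X^\vee)_{-j}=X_j^*$. We use the \emph{tensor identity}
\[
(H\otimes_{H'}X)\otimes Y\cong H\otimes_{H'}(X\otimes Y),
\]
valid for cocommutative Hopf algebras $H'\subseteq H$, an $H'$-module $X$ and an $H$-module $Y$.

\subsection{A division algebra with flat tensor square}

For a ring $E$ with a derivation $\delta$, let $E((x^{-1}))$ be the ring of formal series $\sum_{p\leq p_0}e_px^p$ with the rule $xe=ex+\delta(e)$. A series whose leading coefficient is a unit is invertible. If $K$ is an $E$-bimodule with a compatible derivation, then $K((x^{-1}))$ is an $E((x^{-1}))$-bimodule, as one sees by applying the construction to the square-zero extension $E\oplus K$.

\begin{proposition}\label{prop:flat}
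Let $\g$ be a positively graded Lie algebra with finite-dimensional components, and let $V=\Env(\g)$ be its enveloping algebra. There is a division $k$-algebra $D\supseteq V$ such that $D\otimes D$ is a flat $V$-module, where $x\in\g$ acts by $x(e\otimes e')=xe\otimes e'+e\otimes xe'$.
\end{proposition}

\begin{proof}
\emph{Construction of $D$.} Choose a homogeneous basis $x_1,x_2,\ldots$ of $\g$ with nondecreasing degrees. Let $\g^n$ be the span of the $x_j$ with $j>n$. This is an ideal of $\g$. Put $V_n=\Env(\g^n)$.

For $p\geq n$, the algebra $\Env(\g^n/\g^p)$ is a Noetherian domain. Let $Q_{n,p}\subseteq Q_{0,p}$ be its division ring of fractions. Fix a nonprincipal ultrafilter on the indices $p$, and let $\Omega_n$ be the ultraproduct of the $Q_{n,p}$. This is a division subring of $\Omega_0$, and it contains $V_n$ by the Poincar\'e--Birkhoff--Witt (PBW) theorem. Let $D_n$ be the division subring of $\Omega_n$ generated by $V_n$, and put $D=D_0$.

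The ring $D_n$ is the directed union of the subrings
\begin{equation}\label{eq:tower}
E=V_n[a_1^{-1},\ldots,a_h^{-1}],\qquad 0\neq a_r\in V_n[a_1^{-1},\ldots,a_{r-1}^{-1}].
\end{equation}
These subrings, and hence $D_n$, are stable under $\ad y$ for all $y\in\g$, because $[y,a^{-1}]=a^{-1}[y,a]a^{-1}$.

For $p>n$, the powers of $x_{n+1}$ are left linearly independent over $Q_{n+1,p}$, by the PBW theorem. The same is then true over $\Omega_{n+1}$. Thus $D_{n+1}$ and $x_{n+1}$ generate a skew polynomial ring, with derivation $\ad x_{n+1}$, and $D_n$ is its Ore ring of fractions. In particular,
\begin{equation}\label{eq:laurent}
D_n\subseteq D_{n+1}((x_{n+1}^{-1})).
\end{equation}

\emph{Reduction to a claim.} Fix a $\g$-module $Y$. For a ring $V_n\subseteq E\subseteq D_n$, let $\g^n$ act diagonally on $E\otimes Y\otimes E$, using right multiplication on the first factor and left multiplication on the last. Write its Chevalley--Eilenberg chain complex as
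\[
K_n(E)=E\otimes\textstyle\bigwedge^\bullet\g^n\otimes Y\otimes E.
\]
The outer multiplications make this a complex of $E$-bimodules.

\smallskip
\noindent\textbf{Claim.} \emph{For every $n$, every $E$ as in \eqref{eq:tower} and every $j\geq1$, the map $H_j(K_n(E))\to H_j(K_n(D_n))$ is zero.}
\smallskip

The claim gives $H_j(K_0(D))=0$ for $j\geq1$. The antiautomorphism of $V$ fixing $\g$ induces one of each $Q_{0,p}$, and so extends to $D$. It exchanges right and left multiplication by elements of $\g$. Using it also to regard $Y$ as a right module, we get
\[
\Tor_j^V(Y,D\otimes D)=H_j(\g;Y\otimes D\otimes D)=0\qquad(j\geq1).
\]
Since $Y$ is arbitrary, it suffices to prove the claim.

\emph{Passing from $n$ to $n+1$.} Put $x=x_{n+1}$, $\delta=\ad x$ and $D'=D_{n+1}$. Let $a_r'\in D'$ be the leading coefficient of $a_r$ under \eqref{eq:laurent}, and put
\[
E'=V_{n+1}[(a_1')^{-1},\ldots,(a_h')^{-1}].
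\]
Induction on $r$ shows that all coefficients of $a_r$ lie in $V_{n+1}[(a_1')^{-1},\ldots,(a_{r-1}')^{-1}]$. Thus $E'$ is again of the form \eqref{eq:tower}, and $E\subseteq E'((x^{-1}))$. We show that the claim for $E'$ implies the claim for $E$.

Extend $\delta$ to $K_{n+1}(E')$ by the Leibniz rule, letting it act on $Y$ as $x$. It commutes with the differential. Hence $K_{n+1}(E')((x^{-1}))$, with the coefficientwise differential, is a complex of $E'((x^{-1}))$-bimodules. Define a map of $E$-bimodules
\[
\epsilon\colon K_n(E)\longrightarrow K_{n+1}(E')((x^{-1}))
\]
as follows. For $w\in\bigwedge^\bullet\g^{n+1}$ and $y\in Y$, it sends $c=1\otimes w\otimes y\otimes1$ to $c$, and it sends $1\otimes(x\wedge w)\otimes y\otimes1$ to zero. The boundary of the latter element is sent to $xc+cx+\delta(c)=0$, so $\epsilon$ is a chain map. The same formulas define a compatible map
\[
\epsilon\colon K_n(D_n)\longrightarrow K_{n+1}(D')((x^{-1})).
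\]

This last map is injective on homology. To see this, put $M=H_j(K_{n+1}(D'))$, so that the $j$-th homology of the target is $M((x^{-1}))$. Let $z$ be a $j$-cycle such that $\epsilon(z)$ is a boundary. Clearing denominators in the last tensor factor, we find $0\neq f\in D'[x]$ with
\[
zf\in D_n\otimes\textstyle\bigwedge^j\g^n\otimes Y\otimes D'[x].
\]
We have $D'[x]=V_n\otimes_{V_{n+1}}D'$. By the tensor identity and Shapiro's lemma, $zf$ is homologous to a cycle in the subcomplex
\[
D_n\otimes\textstyle\bigwedge^\bullet\g^{n+1}\otimes Y\otimes D'=D_n\otimes_{D'}K_{n+1}(D'),
\]
whose $j$-th homology is $D_n\otimes_{D'}M$. Write the class of this cycle as a finite sum $\sum_\alpha e_\alpha\otimes\mu_\alpha$, with the $\mu_\alpha$ left linearly independent over $D'$. Expand $e_\alpha=\sum_px^pe_{\alpha p}$ with $e_{\alpha p}\in D'$. Since $\epsilon(zf)=\epsilon(z)f$ is a boundary,
\[
\sum_px^p\sum_\alpha e_{\alpha p}\mu_\alpha=0\quad\text{in }M((x^{-1})).
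\]
If some $e_{\alpha p}$ were nonzero, the largest such $p$ would give a linear relation among the $\mu_\alpha$. So all $e_\alpha$ vanish. Hence $zf$ is a boundary, and so is $z=(zf)f^{-1}$.

Now assume the claim for $E'$, and let $z\in K_n(E)$ be a cycle of positive degree. Each coefficient of $\epsilon(z)$ is a cycle in $K_{n+1}(E')$, and hence a boundary in $K_{n+1}(D')$. By the injectivity just proved, $z$ is a boundary in $K_n(D_n)$.

\emph{Proof of the claim.} We induct on $h$, for all $n$ at once. If $E=V_n$, then $E\otimes Y\otimes E$ is a free $V_n$-module by the tensor identity, and the claim holds. In general, $a_1$ is a combination of PBW monomials in finitely many variables $x_{n+1},\ldots,x_p$, and $a_1'$ is a combination of PBW monomials in $x_{n+2},\ldots,x_p$. After $p-n$ passages from $E$ to $E'$, the first inverted element is therefore a nonzero scalar. It can be omitted, which lowers $h$.
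\end{proof}

\subsection{Koszul duality}

Let $B$ be a commutative Koszul algebra, let $b_1,\ldots,b_n$ be a basis of $B_1$, and let
\[
U=k\langle\xi_1,\ldots,\xi_n\rangle\Big/\Big(\sum_{u,v}f(b_ub_v)\,\xi_u\xi_v\ :\ f\in B_2^*\Big)
\]
be the Koszul dual of $B$. The element $\lambda=\sum_vb_v\otimes\xi_v$ of $B\otimes U$ has square zero. The relations of $U$ are linear combinations of squares $\xi_v^2$ and commutators $[\xi_u,\xi_v]$. As the characteristic is two, $U$ is a cocommutative Hopf algebra in which each $\xi_v$ is primitive. So $\xi_v$ acts on a tensor product of modules by $\xi_v\otimes1+1\otimes\xi_v$.

\begin{proposition}\label{prop:module}
There are a division $k$-algebra $D$ and a $(U,D)$-bimodule $R$ such that $0<\dim_DR<\infty$ and $R\otimes R$ is a flat $U$-module.
\end{proposition}

\begin{proof}
The free algebra $k\langle\xi\rangle$ is the enveloping algebra of the free Lie algebra $\mathfrak l$ on the $\xi_v$. Put
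\[
\mathfrak f=\mathfrak l_{\geq2}\oplus k\xi_1^2\oplus\cdots\oplus k\xi_n^2\subseteq k\langle\xi\rangle.
\]
Since $\ad(\xi_v^2)=(\ad\xi_v)^2$, this is a Lie algebra stable under each $\ad\xi_v$, and it consists of primitive elements. For $I\subseteq\{1,\ldots,n\}$, let $\xi_I$ be the increasing product of the $\xi_v$ with $v\in I$. Consider the products of a $\xi_I$ with an ordered monomial in the $\xi_v^2$ and a basis of $\mathfrak l_{\geq2}$. Their PBW symbols form the monomial basis of the symmetric algebra of $\mathfrak l$. Hence $k\langle\xi\rangle=\bigoplus_I\xi_I\,\Env(\mathfrak f)$.

Let $\mathfrak r\subseteq\mathfrak f$ be the smallest subspace that contains the relations of $U$ and is stable under each $\ad\xi_v$. It is a graded ideal of $\mathfrak f$, and $k\langle\xi\rangle\,\mathfrak r$ is the two-sided ideal defining $U$. Put $\g=\mathfrak f/\mathfrak r$ and $V=\Env(\g)$. Then $V$ is a Hopf subalgebra of $U$, and $U$ is a free right $V$-module with basis $\{\xi_I\}$.

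Take $D$ from Proposition~\ref{prop:flat}, and put $R=U\otimes_VD$. Then $\dim_DR=2^n$. For $x\in\g$ we have $x\xi_I\in\xi_Ix+\sum_{J\subsetneq I}\xi_J\g$. Thus $R$ has a finite filtration by $V$-submodules with quotients isomorphic to $D$. It follows that $D\otimes R$ is flat over $V$, and therefore $R\otimes R\cong U\otimes_V(D\otimes R)$ is flat over $U$.
\end{proof}

We apply this to a Segre product. For graded spaces $X$ and $Y$, write $X\#Y=\bigoplus_jX_j\otimes Y_j$.

\begin{proposition}\label{prop:linear}
Let $S$ and $\Gamma$ be commutative Koszul algebras, with $S$ Gorenstein. Let $A$ be the quotient of $S$ by a linear system of parameters, and let $s$ be its socle degree. Then $B=S\#\Gamma$ is Koszul. Moreover, if $N$ is a flat module over its Koszul dual $U$ and $n\in\{s,s+1\}$, then the sequence
\[
0\to A_0\otimes\Gamma_n^*\otimes N\xrightarrow{\lambda}A_1\otimes\Gamma_{n-1}^*\otimes N\xrightarrow{\lambda}\cdots\xrightarrow{\lambda}A_s\otimes\Gamma_{n-s}^*\otimes N
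\]
is exact at every term before the last.
\end{proposition}

\begin{proof}
Call a finitely generated graded module $X$ \emph{linear} if $\Tor_p(X,k)$ is concentrated in degree $p$ for every $p$. Over a Koszul algebra, if $X$ is linear then so is its shifted first syzygy $(\Omega X)(1)$. So is $X_{\geq1}(1)$, by the sequence $0\to X_{\geq1}\to X\to X_0\to0$.

If $X$ and $Y$ are linear over $S$ and $\Gamma$ respectively, then $X\#Y$ is linear over $B$. This is known (see \cite{BF} and \cite[Chapter~3]{PoPo}), and we recall the argument. The free $B$-module $(S\otimes X_0)\#(\Gamma\otimes Y_0)$ surjects onto $X\#Y$. The kernel has a two-step filtration with quotients
\[
\Omega X\#(\Gamma\otimes Y_0)_{\geq1}\qquad\text{and}\qquad X_{\geq1}\#\Omega Y.
\]
Each is a Segre product of linear modules, shifted so as to start in degree one. The assertion on $\Tor_p$ follows by induction on $p$, for all $X$ and $Y$ at once. Taking $X=Y=k$ shows that $B$ is Koszul.

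The $S$-module $A$ is linear, being resolved by the Koszul complex on the parameters. Hence the $B$-module
\[
X=\bigoplus_{j\geq0}A_j\otimes\Gamma_{j+n-s},
\]
which is $A\#\Gamma$ or $A\#(\Gamma_{\geq1}(1))$, is linear. Since $B$ is Koszul, the Priddy complex $B\otimes U^\vee$ is a free resolution of $k$ \cite[Chapter~2]{PoPo}. Thus the homology of $X\otimes U^\vee$ at $X_j\otimes U_p^*$ is $\Tor_p^B(X,k)_{p+j}$, which vanishes for $j>0$. Dually, the complex of right $U$-modules $(X^\vee\otimes U,\lambda)$ is exact at $X_j^*\otimes U$ for $j>0$. This remains true after applying $-\otimes_UN$.

Finally, $A$ is Gorenstein, so $A^\vee\cong A(s)$ as $S$-modules. This identifies $X_j^*$ with $A_{s-j}\otimes\Gamma^*_{n-(s-j)}$, and $X^\vee\otimes N$ with the sequence in the statement.
\end{proof}

\subsection{From the tensor square to the complex}

In a bigraded space $X=\bigoplus X^{j,n}$, we call $j$ the \emph{degree} and $n$ the \emph{weight}. Let $\hbar$ be a central variable of bidegree $(0,0)$. We write $\widehat X$ for the bigraded space whose components are the spaces of formal Laurent series $X^{j,n}((\hbar))$.

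Let $P$ be a bigraded commutative $k$-algebra that vanishes in negative degrees. Assume that $P$ has a Frobenius splitting $\varphi$ which maps $P^{j,n}$ into $P^{j/2,n/2}$, the latter being zero unless $j$ and $n$ are even. Let $C$ be a free $P$-module with a homogeneous basis $\{e_\alpha\}$ whose degrees are bounded below. Let $L=L_0+\hbar L_1$ satisfy $L^2=0$, where $L_0$ and $L_1$ are $P$-linear endomorphisms of $C$ of bidegree $(1,0)$. Then $\widehat C$ is a complex with differential $L$, and $\mathcal M=\widehat{C\otimes_PC}$ is a complex with differential $\partial=L\otimes1+1\otimes L$.

\begin{proposition}\label{prop:square}
If $H^{j,2n}(\mathcal M)=0$ for all $j\leq2a$, then $H^{a,n}(\widehat C)=0$.
\end{proposition}

\begin{proof}
Extend the splitting to Laurent series by $\varphi(\sum f_r\hbar^r)=\sum\varphi(f_{2r})\hbar^r$. Using the basis, regard elements of $\widehat C$ as columns and elements of $\mathcal M$ as matrices. In both cases, each power of $\hbar$ occurs in only finitely many entries. Then
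\[
\partial w=Lw+wL\tr.
\]
Call a matrix \emph{alternating} if it is symmetric with zero diagonal. If $y$ and $z$ are symmetric, then $\partial y=Ly+(Ly)\tr$ is alternating, and so
\begin{equation}\label{eq:diag}
(\partial y+LzL\tr)_{\alpha\alpha}=\sum_\beta L_{\alpha\beta}^2\,z_{\beta\beta}.
\end{equation}
We prove the following statements in weight $2n$, by induction on $j\leq2a$.
\begin{enumerate}
\item[(I$_j$)] Every symmetric cocycle of degree $j$ equals $\partial y+LzL\tr$ for some symmetric $y$ and $z$.
\item[(II$_j$)] Every alternating cocycle of degree $j$ equals $\partial y$ for some symmetric $y$.
\end{enumerate}
Both hold for $j\ll0$, where $\mathcal M$ vanishes.

Assume (II$_{j-1}$), and let $w$ be a symmetric cocycle of degree $j$. By hypothesis, $w=\partial v$ for some $v$. Then $v+v\tr$ is an alternating cocycle, so it equals $\partial z=Lz+(Lz)\tr$ for a symmetric $z$. Hence $y=v+Lz$ is symmetric, and $\partial y=w+LzL\tr$. This proves (I$_j$).

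Now let $w$ be an alternating cocycle of degree $j$, and write $w=\partial y+LzL\tr$ as in (I$_j$). By \eqref{eq:diag}, we have $\sum_\beta L_{\alpha\beta}^2z_{\beta\beta}=0$ for every $\alpha$. Define
\[
z'_{\alpha\beta}=\varphi(z_{\alpha\alpha}z_{\beta\beta}).
\]
This is a symmetric element of $\mathcal M$, with the same bidegree and the same diagonal as $z$. It satisfies $Lz'=0$, because
\[
(Lz')_{\alpha\mu}=\varphi\Big(\sum_\beta L_{\alpha\beta}^2\,z_{\beta\beta}\,z_{\mu\mu}\Big)=0.
\]
The matrix $z+z'$ is alternating, so it equals $v+v\tr$, where $v$ is its upper triangular part for some total order on the basis. Therefore
\[
LzL\tr=L(v+v\tr)L\tr=\partial\big(Lv+(Lv)\tr\big).
\]
This proves (II$_j$).

Finally, let $u\in\widehat C^{a,n}$ be a cocycle. Applying (I$_{2a}$) to $uu\tr$ and using \eqref{eq:diag}, we get $u_\alpha^2=\sum_\beta L_{\alpha\beta}^2z_{\beta\beta}$. Applying $\varphi$ gives $u_\alpha=\sum_\beta L_{\alpha\beta}\,\varphi(z_{\beta\beta})$, so $u$ is a coboundary.
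\end{proof}

\subsection{The complex that computes \texorpdfstring{$\gamma_i$}{gamma}}

Let $S$ be as in Theorem~\ref{thm:main}. The splitting extends to $\bar k\otimes S$ by $c\otimes f\mapsto\sqrt c\otimes\varphi(f)$, and the other hypotheses are preserved by field extension. So we may assume that $k$ is algebraically closed. For $f\in S_j$, we may replace $\varphi(f)$ by its component of degree $j/2$, so we may also assume that $\varphi$ halves degrees.

Choose a linear system of parameters $\theta_1,\ldots,\theta_d$. The quotient $A$ has socle degree $s$. Put $\theta_0=0$. Fix $0\leq i\leq s/2$, let $m=s+1-2i$, and define
\[
T=k[y_1,\ldots,y_m],\qquad
\Lambda=k[\eta_0,\ldots,\eta_d]/(\eta_0^2,\ldots,\eta_d^2),\qquad
\Gamma=T\otimes\Lambda.
\]
With all variables in degree one, $\Gamma$ is Koszul. Let $U$ be the Koszul dual of $S\#\Gamma$, and take $R$ and $D$ from Proposition~\ref{prop:module}. Write the element $\lambda\in S_1\otimes\Gamma_1\otimes U_1$ as
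\[
\lambda=\sum_{p=1}^my_p\ell_p+\sum_{q=0}^d\eta_q\tau_q,\qquad\ell_p,\tau_q\in S_1\otimes U_1,
\]
and put
\[
L=\sum_{p=1}^my_p\ell_p+\sum_{q=0}^d\eta_q(\theta_q+\hbar\tau_q).
\]
This is the sum of the image of $\lambda$ under $\eta_q\mapsto\hbar\eta_q$ and the central element $\sum_q\eta_q\theta_q$. Both have square zero, so $L^2=0$.

We give $S_a$ the bidegree $(a,a)$. The $p$-th component of a graded module over $T$, $\Lambda$ or $\Gamma$ gets bidegree $(0,-p)$, and $R$ gets bidegree $(0,0)$. Then $L$ has bidegree $(1,0)$. Put $\mathcal K=S\otimes\Gamma^\vee\otimes R$. The part of weight $i$ of the complex $(\widehat{\mathcal K},L)$ is
\begin{equation}\label{eq:complex}
0\to S_0\otimes\Gamma_i^*\otimes\widehat R\to S_1\otimes\Gamma_{i-1}^*\otimes\widehat R\to\cdots\to S_i\otimes\Gamma_0^*\otimes\widehat R\to0,
\end{equation}
where $\widehat R=R((\hbar))$.

\begin{proposition}\label{prop:exact}
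The complex \eqref{eq:complex} is exact in all degrees $a<i$.
\end{proposition}

\begin{proof}
\emph{A free model.} When $m=1$, the module $T^\vee=k[y^{\pm1}]/yk[y]$ has the graded free resolution
\[
F\colon\quad\bigoplus_{r\geq0}Tf_r\longrightarrow\bigoplus_{r\geq0}Te_r,\qquad f_r\mapsto ye_r+e_{r-1},
\]
where $e_{-1}=0$ and $e_r$ maps to $y^{-r}$. Here $e_r$ has bidegree $(0,r)$ and $f_r$ has bidegree $(-1,r-1)$. The differential of $F\otimes_TT^\vee$ is surjective, since $T^\vee$ is both divisible and torsion. Its kernel consists of the finite sums $\sum_rf_r\otimes y^rg$ with $g\in T^\vee$. So the homology is a copy of $T^\vee$ with all bidegrees lowered by $(1,1)$.

For general $m$, let $F$ be the tensor product of these resolutions over the $m$ variables. It is a free resolution of $T^\vee$ lying in degrees $-m,\ldots,0$. There are $T$-linear quasi-isomorphisms
\begin{equation}\label{eq:zigzag}
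F\otimes_TF\longrightarrow F\otimes_TT^\vee\longleftarrow T^\vee,
\end{equation}
of which the second has bidegree $(-m,-m)$.

Put $P=S\otimes T$. It has a splitting that halves bidegrees: send $fy^\nu$ to $\varphi(f)y^{\nu/2}$ if all entries of $\nu$ are even, and to zero otherwise. Consider the free $P$-module
\[
C=S\otimes F\otimes\Lambda^\vee\otimes R,
\]
and give $\widehat C$ the sum of $L$ and the differential of $F$. We are now in the setting of Proposition~\ref{prop:square}.

The map $\widehat C\to\widehat{\mathcal K}$ is a quasi-isomorphism. Indeed, the filtration by the powers of $S_{\geq1}$ is finite in each bidegree, $L$ vanishes on the associated graded complex, and forming Laurent series is exact. By Proposition~\ref{prop:square}, it therefore suffices to show that
\begin{equation}\label{eq:goal}
H^{j,2i}\big(\widehat{C\otimes_PC}\big)=0\qquad\text{for }j\leq2i-2.
\end{equation}

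\emph{The tensor square.} Put $N=R\otimes R$. We have
\[
C\otimes_PC=S\otimes(F\otimes_TF)\otimes(\Lambda\otimes\Lambda)^\vee\otimes N.
\]
By the same filtration argument, \eqref{eq:zigzag} allows us to replace this by
\[
\mathcal N=S\otimes T^\vee\otimes(\Lambda\otimes\Lambda)^\vee\otimes N,
\]
at the cost of adding $(m,m)$ to bidegrees. Since $2i+m=s+1$, condition \eqref{eq:goal} becomes
\begin{equation}\label{eq:goal2}
H^{a,s+1}(\widehat{\mathcal N})=0\qquad\text{for }a\leq s-1.
\end{equation}

Mark operators coming from the first and second factor with one and two primes. Put $\eta_q=\eta_q'$ and $\zeta_q=\eta_q'+\eta_q''$. This change of variables identifies $\Lambda\otimes\Lambda$ with $\Lambda\otimes Z$, where $Z=k[\zeta_0,\ldots,\zeta_d]/(\zeta_0^2,\ldots,\zeta_d^2)$. Thus $\mathcal N=S\otimes\Gamma^\vee\otimes Z^\vee\otimes N$, and the differential of $\widehat{\mathcal N}$ is
\[
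\sum_py_p(\ell_p'+\ell_p'')+\hbar\sum_q\eta_q(\tau_q'+\tau_q'')+\sum_q\zeta_q(\theta_q+\hbar\tau_q'').
\]
Conjugate by the automorphism that multiplies the component $\Lambda_r^*$ of $\Lambda^\vee$ by $\hbar^r$. This removes the factor $\hbar$ from the middle sum and leaves the other two sums unchanged. The differential becomes $\partial_0+\hbar\partial_1$, where
\[
\partial_0=\lambda+\sum_q\zeta_q\theta_q,\qquad\partial_1=\sum_q\zeta_q\tau_q'',
\]
and $\lambda$ acts through the diagonal $U$-module structure on $N$.

It is enough to prove the vanishing \eqref{eq:goal2} for $(\mathcal N,\partial_0)$. Indeed, the lowest coefficient of a cocycle in $\widehat{\mathcal N}$ is a $\partial_0$-cocycle, so a primitive can then be constructed one power of $\hbar$ at a time.

The operator $\sum_q\zeta_q\theta_q$ is the Koszul differential of the regular sequence $\theta_1,\ldots,\theta_d$, and $\zeta_0$ does not occur in $\partial_0$. Filter by the grading of $\Gamma^\vee$; this filtration is finite in each weight. It shows that $(\mathcal N,\partial_0)$ is quasi-isomorphic to
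\[
(A\otimes\Gamma^\vee\otimes N,\lambda)\otimes\big(k[\zeta_0]/(\zeta_0^2)\big)^\vee.
\]
In weight $s+1$, this is the direct sum of the two complexes in Proposition~\ref{prop:linear}, for $n=s+1$ and $n=s$. The module $N$ is flat by Proposition~\ref{prop:module}, so both are exact in degrees $a\leq s-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The complex \eqref{eq:complex} consists of finite-dimensional right vector spaces over the division ring $D((\hbar))$, and its maps are linear. Let $H$ be its cohomology in degree $i$. By Proposition~\ref{prop:exact},
\[
\frac{\dim_{D((\hbar))}H}{\dim_DR}=\sum_{a=0}^i(-1)^{i-a}\dim S_a\,\dim\Gamma_{i-a}.
\]
The Hilbert series of $\Gamma$ is $(1+t)^{d+1}/(1-t)^m$, so the right-hand side equals $\gamma_i$ by \eqref{eq:gamma}. Hence $\gamma_i\geq0$.
\end{proof}

\section{Consequences}\label{sec:consequences}

\begin{proof}[Proof of Theorem~\ref{thm:polytopes}]
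The Ehrhart ring of $\mathcal P$ over $\mathbb F_2$ has a basis of monomials $x^u$, indexed by the lattice points of the cone over $\mathcal P\times\{1\}$. It is Gorenstein because $\mathcal P$ is \cite[Section~6.3]{BH}. Sending $x^u$ to $x^{u/2}$ when $u/2$ is a lattice point, and to zero otherwise, defines a Frobenius splitting. Theorem~\ref{thm:main} gives the first assertion.

If $\mathcal P$ has a regular unimodular flag triangulation, then over any field its Ehrhart ring is standard graded and has a quadratic Gr\"obner basis \cite[Chapter~8]{Stu}. It is therefore Koszul.
\end{proof}

In particular, the conjecture of Ohsugi and Tsuchiya holds for every graph whose symmetric edge polytope has a Koszul Ehrhart ring over $\mathbb F_2$. For bipartite graphs this condition is explicit.

\begin{corollary}
Let $G$ be a connected bipartite graph in which every cycle of length at least six has a chord. Then the $h^*$-polynomial of the symmetric edge polytope of $G$ is $\gamma$-positive.
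\end{corollary}

\begin{proof}
The polytope is reflexive, and its Ehrhart ring is standard graded with a quadratic Gr\"obner basis \cite[Section~2 and Theorem~4.4]{OH}. Apply Theorem~\ref{thm:polytopes}.
\end{proof}

The next two consequences concern rings that need not be toric.

\begin{corollary}\label{cor:initial}
Let $k$ be a perfect field of characteristic two, and let $S=k[x_1,\ldots,x_n]/I$ be a standard graded Gorenstein algebra. If some initial ideal of $I$ is generated by squarefree quadratic monomials, then $h_S(t)$ is $\gamma$-positive.
\end{corollary}

\begin{proof}
The algebra is Koszul because the initial ideal is quadratic. It is $F$-injective because the initial ideal is squarefree, by \cite[Theorem~4.3]{GM} or \cite[Corollary~4.11]{KV}. A Gorenstein $F$-injective ring is $F$-pure \cite{Fed}, so Theorem~\ref{thm:main} applies.
\end{proof}

The initial ideal in Corollary~\ref{cor:initial} need not be Gorenstein. The special case where $I$ is itself monomial gives Gal's inequalities \cite{Gal} for flag homology spheres over $\mathbb F_2$.

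\begin{corollary}
Let $X$ be a Schubert variety in a complex flag variety of any Lie type, embedded by an ample line bundle on the flag variety. If the homogeneous coordinate ring of $X$ is Gorenstein, then its $h$-polynomial is $\gamma$-positive.
\end{corollary}

\begin{proof}
Let $S$ be the corresponding ring over $\overline{\mathbb F}_2$. It is a Frobenius split, Koszul, Cohen--Macaulay domain, and it has the same Hilbert function as the complex ring by the Demazure character formula \cite[Sections~1.1, 2.2 and 3.3--3.5]{BK}. A standard graded Cohen--Macaulay domain with palindromic $h$-polynomial is Gorenstein \cite[Corollary~4.4.6]{BH}. Apply Theorem~\ref{thm:main} to $S$.
\end{proof}

\begin{remark}
Characteristic two is essential to the argument, in particular to Proposition~\ref{prop:square}. We do not know whether Theorem~\ref{thm:main} holds in odd characteristic, or whether Koszulness over $\mathbb Q$ suffices in Theorem~\ref{thm:polytopes}.
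\end{remark}

\end{document}
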